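# On the wave turbulence theory for the deterministic lattice Zakharov–Kuznetsov equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the 3-wave kinetic equation from the Zakharov–Kuznetsov equation on a periodic lattice in dimension $d\ge4$. The dynamics has neither noise nor dissipation, the Gaussian initial data are out of equilibrium, and the collision operator contains the exact resonance condition. The derivation holds on every time interval on which the kinetic solution stays bounded. If $\lambda$ is the strength of the nonlinearity, the side of the lattice may be anything between $\lambda^{-3}$ and $\exp(\lambda^{-c})$.

## 1. Introduction

A weakly nonlinear dispersive equation moves energy between frequencies, and one would like a closed law for this transfer. Wave turbulence theory, which goes back to Peierls, Hasselmann and Zakharov (see [19, 24]), proposes one. If the nonlinearity has size $\lambda$ and the data are random, the mean square of the Fourier coefficients should solve a kinetic equation at the *kinetic time* $t\sim\lambda^{-2}$. Cubic nonlinearities lead to 4-wave equations and quadratic ones to 3-wave equations.

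The 4-wave case is now well understood for the Schrödinger equation. Building on Erdős and Yau [9], Lukkarinen and Spohn [16] treated equilibrium correlations on a lattice in dimension $d\ge4$. Out of equilibrium, after [3, 4], Deng and Hani reached the kinetic time [5] and then the whole lifespan of the kinetic solution [6]. Recent results for lattice models include [15, 21].

Less is known for three waves. Faou [10] obtained linearized results. Ampatzoglou, Collot and Germain [1] and Brun [2] treated quadratic equations below the kinetic time. The model example is the Zakharov–Kuznetsov (ZK) equation
$$\partial_t\psi=-\partial_1\Delta\psi+\lambda\,\partial_1(\psi^2).\tag{1.1}$$
Ma [17] came within a small power of the kinetic time for (1.1) with viscosity.

The work closest to ours is that of Staffilani and Tran [20], extended in [11]. They put (1.1) on a lattice in dimension $d\ge2$ and reach a small multiple of the kinetic time. To do so they add a noise that randomizes phases, and they replace the resonance condition by a Lorentzian of fixed width. Both changes respond to the vanishing of the dispersion relation on the *ghost manifold* $\{k^1=0\}$, where the usual crossing estimates fail [14]. It is argued in [20] that no kinetic limit should be expected without the noise. We show that for $d\ge4$ neither change is needed, and that the time need not be small.

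**Theorem 1 (Rough statement of Theorem 3).** *Let $d\ge4$. The two-point function of the deterministic lattice equation (1.1) with Gaussian data converges, at the kinetic time, to the solution of the 3-wave kinetic equation with exact resonances, for as long as that solution is bounded.*

We know of no published derivation of a nonlinear 3-wave kinetic equation from a deterministic equation that reaches the kinetic time. Dimensions $2$ and $3$ are not covered here. The lattice is much larger than the mean free path $\lambda^{-2}$, but we do not send its size to infinity at fixed $\lambda$.

### 1.1. Novelties of the approach

**(i) The ghost manifold.** The interaction coefficient vanishes on the ghost manifold, and this compensates the degeneracy of the resonant surfaces. Their weighted measure is finite, up to logarithmic singularities that act only as damping. Very long waves need one further cancellation (Proposition 14).

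**(ii) One expansion for all times.** The long-time proof in [6] restarts the expansion on successive time layers. We expand only once. A counterterm built from the kinetic solution turns the leading diagrams into a sum of the type introduced by Wild [22], whose radius of convergence exceeds $1$ on the whole lifespan. Renormalized propagators were used for a linear problem in [8]. The resummation into skeleton graphs is due to Wyld [23] and to Martin, Siggia and Rose [18], and its lowest order is Kraichnan's approximation [12].

**(iii) Operator norms in place of crossing estimates.** We orient each graph acyclically, as in [13], and bound it by a product of operator norms, in the spirit of [7]. Lemma 10 shows that the number of small factors is proportional to the size of the graph outside its ladders. It plays the role of the rigidity theorem of [5].

**(iv) The remainder.** Gaussian analysis bounds the derivative of the truncated expansion with respect to the data. The symplectic structure then bounds its inverse, so the linearized equation needs no separate expansion.

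## 2. Settings and main result

### 2.1. The set up

On $(\mathbb Z/L\mathbb Z)^d$ let $\partial_j\psi(x)=\frac12(\psi(x+e_j)-\psi(x-e_j))$ and $\Delta=\sum_j\partial_j^2$. Up to normalization, (1.1) is then the lattice equation of [20] without its noise. Let $\hat\psi(k)=L^{-d/2}\sum_x\psi(x)e^{-ik\cdot x}$, where $k$ lies in the grid $(2\pi/L)\mathbb Z^d$ of $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$. Integrals over the torus or the grid have total mass one. We write
$$s_k=\sin k^1,\qquad \sigma_k=\operatorname{sign}s_k,\qquad \omega_k=s_k\sum_{j=1}^d\sin^2k^j,$$
$$q=k-p,\qquad \Omega=\omega_p+\omega_q-\omega_k,\qquad V=|s_ks_ps_q|,\qquad T=\lambda^{-2}.$$
The modes with $s_k=0$ are constant in time, and we set them to zero. On the remaining set $\Lambda^*$ put $\hat\psi(T\tau,k)=|s_k|^{1/2}e^{iT\tau\omega_k}a(\tau,k)$. Then (1.1) becomes
$$\partial_\tau a=\mathcal N(a,a),\qquad \mathcal N(a,a)(k)=i\sigma_kT^{1/2}L^{-d/2}\sum_pV^{1/2}e^{iT\tau\Omega}a(p)a(q).\tag{2.1}$$

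We take $a(0,k)=\sqrt{n_{\rm in}(k)}\,g_k$. The $g_k$ are standard complex Gaussians, independent apart from the relation $g_{-k}=\overline{g_k}$. We assume that $n_{\rm in}:\mathbb T^d\to(0,\infty)$ is Hölder continuous, even and, like $\omega$, $\pi$-periodic in $k^2,\dots,k^d$.

### 2.2. The kinetic equation and the main theorem

With $\pi\delta(\Omega)=\lim_{\varsigma\downarrow0}\operatorname{Re}(\varsigma-i\Omega)^{-1}$, define
$$Q(f,g)(k)=4\pi\!\int\! V\delta(\Omega)f(p)g(q)\,dp,\qquad \nu[f](k)=4\lim_{\varsigma\downarrow0}\int\frac{\sigma_k\sigma_qVf(p)}{\varsigma-i\Omega}\,dp.\tag{2.2}$$
The 3-wave kinetic equation is $\partial_\tau n=Q(n,n)-2\operatorname{Re}\nu[n]\,n$, that is,
$$\partial_\tau n_k=4\pi\int V\delta(\Omega)\big(n_pn_q-\sigma_k\sigma_qn_kn_p-\sigma_k\sigma_pn_kn_q\big)dp,\qquad n(0)=n_{\rm in}.\tag{2.3}$$

Let $w(k)=\sum_{j\ge2}|\sin2k^j|^{-1}$ and $\ell=\log w$. Functions are defined where $w<\infty$ and set to zero elsewhere. We call $f$ *regular* if, for some $\alpha,N>0$,
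$$|f|\lesssim\ell^N,\qquad |f(k)-f(k')|\lesssim|k-k'|^\alpha\big(w(k)+w(k')\big)^{1/10}.\tag{2.4}$$
By interpolation between the two bounds, any other positive exponent in place of $1/10$ gives the same class. In particular, regular functions form an algebra.

**Proposition 2.** *Let $d\ge4$. Equation (2.3) has a unique maximal solution $n\ge0$ on $[0,\tau_{\max})$ that is bounded and regular on compact subintervals. If $\tau_{\max}<\infty$, then $\sup_kn$ is unbounded as $\tau\to\tau_{\max}$.*

*Let $\tau_*<\tau_{\max}$ and $\nu=\nu[n]$. On $[0,\tau_*]$ we have $\operatorname{Re}\nu\ge-C$. For some $\rho_1>1$, the solution of*
$$\partial_\tau n^\rho=\rho\,Q(n^\rho,n^\rho)-2\operatorname{Re}\nu\;n^\rho,\qquad n^\rho(0)=n_{\rm in},\tag{2.5}$$
*is analytic in $|\rho|\le\rho_1$, and $n^1=n$. The functions $\nu$, $n^\rho$ and each of their $\tau$-derivatives are regular, uniformly in $\tau$ and $\rho$.*

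**Theorem 3.** *Let $d\ge4$ and $\tau_*<\tau_{\max}$. There is $c>0$ such that the following holds for small $\lambda$ and all $L$ with $\lambda^{-3}\le L\le\exp(\lambda^{-c})$. On an event $\mathcal E$ of probability at least $1-\exp(-\lambda^{-c})$, the solution of (1.1) exists up to time $\tau_*\lambda^{-2}$. For $0\le\tau'\le\tau\le\tau_*$:*

*(i) $\displaystyle L^{-d}\sum_{k\in\Lambda^*}\Big|\mathbb E\big[\mathbf 1_{\mathcal E}|a(\tau,k)|^2\big]-n(\tau,k)\Big|\le\lambda^c$.*

*(ii) For every $k\in\Lambda^*$ with $\min_{j\ge2}|\sin2k^j|\ge\lambda^c$,*
$$\Big|\mathbb E\big[\mathbf 1_{\mathcal E}\,a(\tau,k)\overline{a(\tau',k)}\big]-e^{-\int_{\tau'}^\tau\nu(\cdot,k)}\,n(\tau',k)\Big|\le\lambda^c.$$

Estimate (ii) is uniform in $k^1$, so it includes modes next to the ghost manifold. The event $\mathcal E$ appears because the energy of (1.1) is not coercive and gives no global existence.

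## 3. Duhamel expansions

### 3.1. Parameters and reference kernels

Let $I=[0,\tau_*]$. Only finitely many $\tau$-derivatives will be used, so we may fix a common exponent $\alpha\le1/20$ in (2.4). Choose $\alpha\gg\eta\gg\eta'\gg\kappa\gg\varepsilon>0$ and set
$$T_1=\lambda^{-\eta},\quad \varrho=\lambda^{\eta'},\quad \mu=\lambda^\kappa,\quad \Theta=\lambda^{-\varepsilon},\quad m=\lceil\Theta\rceil,\quad b=\tfrac12-\varepsilon .$$
Implicit constants do not depend on $\lambda$, $L$ or $k$. The exponent in $\Theta^C$ never depends on $\varepsilon$, so $\Theta^C$ is negligible against any fixed power of $\mu$. The constant $c$ of Theorem 3 will be $\varepsilon/2$.

The *strip* is $\mathcal S=\{w\ge1/\varrho\}$, of measure $O(\varrho)$. Let $\chi$ be a smooth function of $\varrho w$, equal to $1$ off $\mathcal S$ and to $0$ where $w\ge2/\varrho$. For $\tau>\tau'$ define
$$R^0(\tau,\tau';k)=e^{-\int_{\tau'}^\tau\chi\nu},\qquad C^\rho(\tau,\tau';k)=R^0(\tau,\tau';k)\,\chi n^\rho(\tau',k).$$
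For $\tau<\tau'$ put $R^0=0$ and $C^\rho(\tau,\tau';k)=C^\rho(\tau',\tau;-k)$. On the grid we replace $w$ by $\min(w,2/\varrho)$. These kernels still satisfy (2.4), and now $\ell\lesssim\log T$.

By smooth extension, $R^0$ and the two halves of $C^\rho$ have the form $\mathbf 1_{\pm(\tau-\tau')>0}M(\tau,\tau';k)$. Here $M$ is smooth and compactly supported in $(\tau,\tau')\in\mathbb R^2$, and it is regular in $k$ together with its time derivatives. We call these *reference kernels*. A Fourier expansion of $M$ reduces estimates for them to the case
$$M=e^{i\xi\tau+i\xi'\tau'}\zeta(\tau-\tau')f(k),$$
with $\zeta$ a smooth cutoff and $f$ regular. All our bounds grow polynomially in $\xi,\xi'$, while the Fourier coefficients decay rapidly, so we suppress the exponential. A smooth cutoff at $|\tau-\tau'|\approx T_1/T$ splits a reference kernel into a *short* part and a *long* part.

### 3.2. The renormalized expansion

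For kernels $R$ and $C$ define
$$\mathsf M[R,C]=4T\!\int\!\sigma_k\sigma_qVe^{iT(\tau-\tau')\Omega}R(q)C(p)\,dp,\qquad \mathsf M'[C]=2T\!\int\! Ve^{iT(\tau-\tau')\Omega}C(p)C(q)\,dp,$$
where the integrals are over the grid and $R,C$ are evaluated at $(\tau,\tau')$. Kernels act as integral operators on functions of $\tau\in I$. Our counterterm is
$$S(\rho)=\rho\,\mathsf M[R^0,C^\rho]=\sum_{j\ge1}\rho^jS_j .$$
Consider the equation
$$\partial_\tau a+S(1)a=z\,\mathcal N(a,a)+S(z^2)a ,\tag{3.1}$$
which is (2.1) when $z=1$. It has a formal solution $a^z=\sum_nz^na_n$ with $a^z(0)=a(0)$. Each $a_n$ is a polynomial of degree at most $n+1$ in $a(0)$.

We use two copies $a^{z_1},a^{z_2}$ with the same initial datum, and compute modulo $z_1^{m+1}$ and $z_2^{m+1}$. Fix $1<\rho_0<\sqrt{\rho_1}$. The norm of a polynomial in $z_1,z_2$ is the sum of the norms of its coefficients, weighted by $\rho_0^{\rm degree}$. Exchanging this sum with a norm in $k$ costs at most $(m+1)^2\lesssim\Theta^2$.

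Let $C_{ij}=\mathbb E[a^{z_i}(\tau,k)a^{z_j}(\tau',-k)]$. Let $R_i$ be the mean linear response of $a^{z_i}$ to a forcing term in (3.1). Wick's theorem expands both in cubic graphs, with the following rules.

- A vertex belongs to one copy $i$. It has one *response* half-edge and two *field* half-edges. It carries the factor $2iz_i\sigma T^{1/2}L^{-d/2}V^{1/2}e^{iT\tau\Omega}\mathbf 1_I(\tau)$, where $\sigma$ refers to the momentum leaving by the response half-edge.
- A response line runs from a response half-edge to a field half-edge. A covariance line joins two field half-edges.
- Following the response lines from any vertex leads to an external leg.
- One sums over all such assignments, with the symmetry factor of the underlying graph.

A subgraph without external legs that is attached by one edge vanishes, because $V=0$ at zero momentum. Grouping the other graphs along their two-edge cuts gives the Dyson–Wyld equations [18, 23]:
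$$R_i=\big(\partial_\tau+S(1)-S(z_i^2)+\Sigma_i\big)^{-1},\qquad C_{ij}=R_i\big(n_{\rm in}\,\delta_0\otimes\delta_0+\Pi_{ij}\big)R_j^* .\tag{3.2}$$
The star denotes the adjoint, taken coefficient by coefficient. The self-energies $\Sigma_i$ and $\Pi_{ij}$ are sums over the graphs with two external legs that become 3-edge-connected when these legs are joined. The lines of these graphs carry the full kernels $G=(R_i,C_{ij})$. In $\Sigma_i$ one external leg is a response half-edge, and in $\Pi_{ij}$ both are.

The graph with two vertices contributes $z_i^2\mathsf M[R_i,C_{ii}]$ to $\Sigma_i$ and $z_iz_j\mathsf M'[C_{ij}]$ to $\Pi_{ij}$. We call the other graphs *skeletons*. They have no multiple edges. Since they have at most $2m$ vertices, (3.2) is an identity between finite sums.

Let $G^0=(R^0,C^{z_iz_j})$ and $D=G-G^0$. Sobolev spaces always refer to the variable $\tau$, and $\mathcal H^\beta=H^\beta\otimes H^\beta$. Multiplication by $\mathbf 1_I$ is bounded on $H^{\pm b}$. Let $\mathsf d(k)$ be the norm of $D(k)$ from $H^{1-b}(I)^*$ to $H^{1-b}(I)$. This norm dominates:

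- the supremum of the kernel;
- the norm from $H^{-b}$ to $H^b$;
- the norm in $\mathcal H^{\beta_0}$, where $\beta_0=\frac14+\frac\varepsilon2$.

The last point holds because the embedding $H^{1-b}(I)\subset H^{\beta_0}(I)$ is in the Schatten class of order $4$. Self-energies are measured in the norm from $H^b$ to $H^{-b}$, denoted $|\cdot|_b$.

**Proposition 4.** *There is $C_1$ such that, for small $\lambda$,*
$$\mathsf d\le\mu\ \text{ off }\mathcal S,\qquad \mathsf d\le\Theta^{C_1}\ \text{ on }\mathcal S.\tag{3.3}$$

## 4. Dispersive estimates

### 4.1. The resonant surfaces

For $E\in\mathbb R$ and $0<\varsigma\le1$ let $\Phi_\varsigma=\varsigma^{-1}\langle(\Omega-E)/\varsigma\rangle^{-2}$. All estimates are uniform in $E$.

**Lemma 5.** *Let $F\ge0$ depend only on $p^1$ and on one coordinate $p^j$ with $j\ge2$. Assume $\|F\|_{L^2(dp^j)}\le1$ for each $p^1$. Then*
$$|s_k|\int F\Phi_\varsigma\,dp\lesssim\min\big(\ell(k),\log\tfrac2\varsigma\big),\qquad\int|s_p|F\Phi_\varsigma\,dp\lesssim w(k).\tag{4.1}$$
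*Moreover,*
$$\int_{s_ps_q\le0}V\Phi_\varsigma\,dp\lesssim1.\tag{4.2}$$

*Proof.* Put $\theta=p^1-k^1/2$ and
$$u=s_p+s_q=2\sin\tfrac{k^1}2\cos\theta,\qquad v=s_p-s_q=2\cos\tfrac{k^1}2\sin\theta .$$
At fixed $p^1$,
$$\Omega=\text{const}-\sum_{j\ge2}A_j\cos(2p^j-\phi_j),\qquad4A_j^2=u^2\cos^2k^j+v^2\sin^2k^j.\tag{4.3}$$
The law of $A\cos\phi$ has a density of $L^{12/7}$ norm $O(A^{-5/12})$. With a weight $F(\phi)$ of $L^2$ norm one, Hölder's inequality gives an $L^{6/5}$ norm $O(A^{-1/6})$. Since $d\ge4$, there are two further indices $i,i'\ge2$. By Young's inequality, the density of $\Omega$ under $F\,dp^2\cdots dp^d$ is
$$\lesssim A_j^{-1/6}(A_iA_{i'})^{-5/12}.\tag{4.4}$$
Also
$$A_j\gtrsim|s_k|\min(|\cos\theta|,|\sin\theta|)+(|s_p|+|s_q|)/w(k),$$
and $|s_p|+|s_q|\ge|s_k|$. Integrating $(\varsigma+\min_jA_j)^{-1}$ in $\theta$ gives (4.1).

For (4.2) it suffices to show that the integral of $V$ over $\{s_ps_q\le0,\ |\Omega-E|\le\varsigma\}$ is $O(\varsigma)$. On this set $|u|\le|v|$, so $A_j\ge|u|/2$. This settles the range $|\cos\theta|\ge\frac12$, where $|u|\ge|s_k|/2$.

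In the other range, $|v|\approx v_0:=|\cos(k^1/2)|$, $V\lesssim v_0^2|s_k|$ and $|s_k|\,d\theta\lesssim du$. Put $A=v_0\max_{j\ge2}|\sin k^j|\lesssim\max_jA_j$. The values $|u|\le\varsigma$ contribute $O(\varsigma)$. So do the values $|u|\le A$, where (4.4) gives the density bound $A^{-1/6}|u|^{-5/6}$. Finally,
$$\omega_p+\omega_q=uY+O(A),\qquad Y=s_p^2-s_ps_q+s_q^2+\sum_{j\ge2}\sin^2p^j,\qquad v_0^2\lesssim Y\lesssim1 .$$
The remaining values of $|u|$ therefore lie in two intervals, each with endpoints of ratio $O(v_0^{-2})$. They contribute $O(\varsigma v_0^2\log(2/v_0))$. ∎

Let $W$ denote a sum of boundedly many translates of $w^{1/8}$. Then (4.1) applies to $W^2$, term by term. It also applies to any product of powers of translates of $\ell$ with one such $W$.

**Lemma 6.** *Let $|F|\le W$ and $|F(p)-F(p')|\le|p-p'|^\alpha(W(p)+W(p'))$, with $\alpha\le1/20$. Let $g$ be a bounded function of $p^1$, and let $\varphi\in C_c^\infty(\mathbb R\setminus\{0\})$. For $r\ge1$,*
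$$\Big|\int\varphi(t/r)\int|s_ks_p|\,gF\,e^{it(\Omega-E)}dp\,dt\Big|\lesssim r^{-\alpha}w(k)^\alpha\ell(k).$$

*Proof.* The $t$-integral equals $r\Psi'(r(\Omega-E))$ for a Schwartz function $\Psi$. With the notation of (4.3), partition the variable $p^2$ smoothly into regions $|\sin(2p^2-\phi_2)|\approx2^{-i}$. We claim that each region contributes at most
$$C\int_{\rm region}|s_ks_p|\,(rA_24^{-i})^{-\alpha}\,W\Phi_{1/r}\,dp .$$
This is trivial where $rA_24^{-i}\le1$. Elsewhere, mollify $F$ in $p^2$ at scale $h=(rA_22^{-i})^{-1}$. Local averages of $W$ are $O(W)$, so the error is $O(h^\alpha W)$. In the mollified term integrate by parts in $p^2$, using $|\partial_2\Omega|\approx A_22^{-i}$. This gains the factor $h^\alpha+(rA_24^{-i})^{-1}$ and proves the claim.

Now use $|s_p|A_2^{-\alpha}\lesssim w(k)^\alpha$, and apply (4.1) to $W^2+|\sin(2p^2-\phi_2)|^{-4\alpha}$. ∎

**Lemma 7.** *If $g$ is a bounded function of $q^1$, then*
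$$\sup_x\Big|\int s_q\,g\,e^{it\omega_q+iq\cdot x}dq\Big|\lesssim\langle t\rangle^{-7/6}.$$
*The same bound holds on the grid for $|t|\lesssim T$.*

*Proof.* Each integral in $q^j$, $j\ge2$, is zero or has the modulus of a Bessel function $J_n(A)$ with $A=ts_q/2$. We use the classical bounds
$$|J_n(A)|\lesssim\langle A\rangle^{-1/3},\qquad |J_n(A)|\lesssim\langle A\rangle^{-1/4}\langle|A|-|n|\rangle^{-1/4},$$
the first in two coordinates and the second in a third. For $|t|\ge1$ this gives
$$|t|^{-11/12}\int\langle|ts_q|/2-|n|\rangle^{-1/4}dq^1\lesssim|t|^{-7/6}.$$
On the grid, Poisson summation gives sums of Bessel functions whose indices are spaced by at least $L/2\gg T$. Only one of them is not negligible. The majorant varies in $q^1$ on the scale $1/|t|\gg1/L$, so its sum is comparable to its integral. ∎

### 4.2. Estimates of the collision operators

*Proof of Proposition 2.* Take $\alpha\le1/20$ no larger than the Hölder exponent of $n_{\rm in}$. Put $\|f\|_0=\sup|f|/\ell$. Let $\|f\|_\alpha$ be $\|f\|_0$ plus the best constant in the second bound of (2.4).

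Write $(\varsigma-i\Omega)^{-1}=\int_0^\infty e^{it\Omega-\varsigma t}dt$ and decompose dyadically in $t$. By Lemma 6 the limits in (2.2) exist for regular $f,g$. The piece $|t|\approx r$ is $O(\ell\min(1,r^{-\alpha}w^\alpha))$, and it changes by $O(r^2|k-k'|^\alpha)$ between $k$ and $k'$. Hence $Q(f,g)$ and $\nu[f]$ are regular, with a possibly smaller exponent.

Let $B=Q(f,g)$, or let $B=\operatorname{Re}\nu[f]$ and $g=1$. In these cases the exponent is preserved:
$$\|B\|_0\lesssim\|f\|_0\|g\|_0,\qquad\|B\|_\alpha\lesssim\|f\|_\alpha\|g\|_0+\|f\|_0\|g\|_\alpha.\tag{4.5}$$
The first bound is (4.1). For the second, normalize its right side and put $h=|k-k'|$. It suffices to bound $B(k)-B(k')$ by $(hw)^\alpha\ell$, with $w$ the larger of its two values. We may assume that $hw$ is small, so that $w$ is essentially constant on the segment from $k$ to $k'$. If $|s_k|\le2h$, then (4.1) bounds both values by $\min(hw,\ell)$. Otherwise $s$ is also essentially constant on the segment, and we proceed in three steps.

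1. Cut the $t$-integral smoothly at $|t|\approx1/h$. By Lemma 6 this costs $(hw)^\alpha\ell$.
2. Change $k$ to $k'$ in the phase. By Lemma 6 this costs $\sum_{r\le1/h}hr\cdot r^{-\alpha}w^\alpha\ell$.
3. The remaining kernel is $O(\Phi_h)$. By (4.1), changing $g(k-p)$ costs $h^\alpha\ell$, and changing the Lipschitz weight $V$ or $\sigma_k\sigma_qV$ costs $\min(hw,\ell)$.

This proves (4.5).

Now define iterates by $\partial_\tau n'=Q(n,n)-2\operatorname{Re}\nu[n]\,n'$, where $n$ is the previous iterate and $n'(0)=n_{\rm in}$. Let $M=\sup n_{\rm in}$ and suppose $0\le n\le2M$. By (4.2), the region $s_ps_q\le0$ contributes $O(M^2)$ to $Q$ and $O(M)$ to $\operatorname{Re}\nu$. In the other region, resonance forces $\sigma_k=\sigma_p=\sigma_q$. That region contributes some $\Gamma\ge0$ to $2\operatorname{Re}\nu$, and at most $M\Gamma$ to $Q$, because $n_pn_q\le M(n_p+n_q)$. Thus $\operatorname{Re}\nu\ge-CM$ and
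$$\partial_\tau n'\le\Gamma(M-n')+CM(M+n').$$
So $0\le n'\le2M$ for $\tau\le c/M$. By (4.5) the iterates converge in $\|\cdot\|_0$, and they satisfy a linear Gronwall inequality in $\|\cdot\|_\alpha$. This gives existence, uniqueness and the continuation criterion.

The Picard iterates for the Duhamel form of (2.5) are polynomials in $\rho$ with nonnegative coefficients, which increase along the iteration. At $\rho=1$ they increase to $n$. By (4.5) and Gronwall's inequality they stay bounded in $\|\cdot\|_0$ for real $\rho$ slightly larger than $1$. They therefore converge in a closed disc of radius $\rho_1>1$, inside the disc of convergence, and (4.5) bounds them in $\|\cdot\|_\alpha$. Regularity of the $\tau$-derivatives follows by differentiating the equations. ∎

From now on, momenta lie on the grid. Its cells have diameter $O(\lambda^3)$. For $\varsigma\ge\lambda^2$, both $\Phi_\varsigma$ and the truncated weight $w$ vary by bounded factors on a cell. Hence (4.2) and the first bound in (4.1) hold for sums with these weights. Define
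$$\mathsf Kf(k)=T\int V\langle T\Omega\rangle^{-1+4\varepsilon}f(p)\,dp .$$

**Lemma 8.** *We have $\mathsf K1\lesssim\Theta^C$ and $\mathsf K\mathbf 1_{\mathcal S}\lesssim\Theta^C\varrho^{1/2}$, also with $\Omega-E$ in place of $\Omega$. For $r\ge9/5$,*
$$\|\mathsf K\|_{L^r\to L^{5r/4}}\lesssim\Theta^C,\qquad\|\mathsf K\|_{L^r\to L^\infty}\lesssim\Theta^CT^{1/r}.$$

*Proof.* The first claims follow from (4.1), summed over dyadic $\varsigma$. The last follows by interpolation, since the kernel is $O(T)$.

The kernel $Ve^{it\Omega}$ is a convolution kernel, up to bounded multipliers. Its norm on $L^2$ is $O(\langle t\rangle^{-7/6})$ by Lemma 7, and it is bounded from $L^1$ to $L^\infty$. So its norm from $L^{9/5}$ to $L^{9/4}$ is $O(\langle t\rangle^{-28/27})$, which is integrable.

Choose $\varphi\ge0$ with compactly supported Fourier transform and $\varphi\ge1$ on a large interval. The kernel of $\mathsf K$ is bounded by $CT^{4\varepsilon}\sum V\varsigma^{-1}\varphi(\Omega/\varsigma)$, summed over dyadic $\varsigma\in[1/T,1]$. Each term is an integral of $Ve^{it\Omega}$ over $|t|\lesssim T$ with a bounded weight. This proves the case $r=9/5$. Interpolate with $r=\infty$. ∎

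### 4.3. The counterterm

**Lemma 9.** *(a) For $k\notin\mathcal S$ and $|\rho|\le\rho_1$,*
$$\big|S(1)-\nu\,\delta(\tau-\tau')\big|_b+\big|\mathsf M'[C^\rho]-Q(n^\rho,n^\rho)\,\delta(\tau-\tau')\big|_b\lesssim\mu^2 .$$
*(b) For every $k$, the operator $\bar R=(\partial_\tau+S(1))^{-1}$ has norm $O(\Theta)$ from $H^{-b}$ to $H^{1-b}(I)$, and from $H^{1-b}(I)^*$ to $H^b$.*

*Proof.* (a) Decompose the kernels dyadically in $t=T(\tau-\tau')$. Each piece is a Fourier multiplier in $\tau$, whose symbol is an integral as in Lemma 6. The pieces with $|t|\ge T_1$ have total norm $O(T_1^{-\alpha}\varrho^{-C})$ on $L^2$. Replacing their sums by integrals costs $(T/L+L^{-\alpha}\varrho^{-C})(\log T)^C$.

In the pieces with $|t|\le T_1$ we make three replacements. We replace $\tau'$ by $\tau$ in the amplitude and in the test function, at cost $T_1^2T^{-b}(\log T)^C$. We replace sums by integrals, at cost $L^{-\alpha}(T_1/\varrho)^C$. We remove $\chi$, at cost $\varrho^{1/3}$ by (4.1). By Lemma 6, what remains differs from (2.2) by $O(T_1^{-\alpha}\varrho^{-C})$. All these errors are $O(\mu^2)$.

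(b) Conjugate $S(1)$ by $e^{\gamma\tau}$, with $\gamma\ge1$. The result is $S_\gamma=4T\int\sigma_k\sigma_qVK_p\,dp$, where $K_p$ has kernel
$$\mathbf 1_{\tau>\tau'}e^{(iT\Omega-\gamma)(\tau-\tau')}M(\tau,\tau').$$
Here $0\le M(\tau,\tau)\le C$, and the derivatives of $M$ are $O(N_p)$, with $N_p=(\ell(p)\ell(q))^N$.

For $f$ supported in $I$, let $x=(\partial_\tau+\gamma-iT\Omega)^{-1}f$. Then
$$\|x\|_2^2\approx\int\frac{|\hat f(\xi)|^2\,d\xi}{(\xi-T\Omega)^2+\gamma^2},$$
and the adjoint resolvent gives the same norm. Integrating by parts once in $\tau'$ and once in $\tau$, we get
$$\operatorname{Re}\langle f,K_pf\rangle=\tfrac12M(\tau_*,\tau_*)|x(\tau_*)|^2+\gamma\int_IM(\tau,\tau)|x|^2d\tau+O\big(N_p\|x\|_2^2\big).$$
By (4.1), the error term contributes $O(\gamma^{-1}\log T)\|f\|_2^2$ after integration in $p$. The main terms are nonnegative and $O(\gamma\|x\|_2^2)$. They can only harm us where $\sigma_k\sigma_q<0$.

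Where $s_ps_q\le1/\log T$, the main terms contribute $O(\|f\|_2^2)$, by (4.2) and (4.1). On the rest of the harmful region, $\sigma_p=\sigma_q=-\sigma_k$, so $|\Omega|\ge(\log T)^{-3/2}$. There only frequencies $|\xi|\ge T/(\log T)^2$ matter, and the contribution is $O(\lambda^{1/2}\|f\|^2_{H^{1/4}})$. Thus
$$\operatorname{Re}\langle f,S_\gamma f\rangle\ge-C(1+\gamma^{-1}\log T)\|f\|_2^2-C\lambda^{1/2}\|f\|_{H^{1/4}}^2 .$$

By (4.1), $S(\rho)$ and $S_\gamma$ have norm $O((\log T)^C)$ on $L^2$. If $f'+\gamma f+S_\gamma f=g$ on $I$ and $f(0)=0$, it follows that $\|f\|_{H^{1/4}}\lesssim(\log T)^C\|f\|_2+\|g\|_2$. Take $\gamma=C\sqrt{\log T}$ and pair the equation with $f$. This gives $\|f\|_2\lesssim\|g\|_2$, so $\|\bar R\|_{L^2\to L^2}\le e^{C\sqrt{\log T}}$.

The claim now follows from the identity $\bar R=J-JS(1)J+JS(1)\bar RS(1)J$, where $J=\partial_\tau^{-1}$. ∎

## 5. Feynman diagrams

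This section is combinatorial. Consider a skeleton whose external legs are attached to $v_{\rm in}$ and $v_{\rm out}$. Each internal edge is labelled *long* or *short*, except for at most one edge, labelled *wild*.

We order the vertices from $v_{\rm in}$ to $v_{\rm out}$ and orient each edge from its earlier to its later end. The external legs point into $v_{\rm in}$ and out of $v_{\rm out}$. This orientation is unrelated to the direction of the response lines. We require each vertex to be a *split* (one input, two outputs) or a *merge* (two inputs, one output). The single input of a split, or the single output of a merge, is its *stem*. The other two edges are its *prongs*.

- A *block* is a split followed immediately by a merge, the two being joined by a *middle edge*. It has two inputs and two outputs.
- A *rung* is a block whose middle edge is short or wild.
- A *ladder* is a sequence of rungs in which the outputs of each are the inputs of the next. The inputs and outputs are called *rails*.
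- A *pure ladder* is a skeleton made of $v_{\rm in}$, one ladder, and $v_{\rm out}$.

**Lemma 10.** *There are an ordering and a family of disjoint blocks with the following property. Let $g$ be the number of blocks with a long middle edge, plus the number of short edges that are the stem of a vertex lying in no block. Then the number of vertices outside rungs and the number of maximal ladders are $O(g+1)$. If $g=0$, the skeleton is a pure ladder.*

*Proof.* We build the ordering step by step. A *piece* is a 2-edge-connected subgraph $H$ with several vertices, none yet ordered. One edge leaves it, at a vertex called its *exit*. All other edges joining it to the rest of the graph come from ordered vertices, and their endpoints in $H$ are *active*. The first piece is the whole skeleton, with $v_{\rm in}$ active and $v_{\rm out}$ as exit.

**Step 1: Gain moves.** An edge $xx'$ of $H$ is *marked* in three cases:

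- (a) it is long and both ends are active;
- (b) it is short, $x$ is active, and $x'$ is neither active nor the exit;
- (c) it is short, both ends are active, and $x$ has another active neighbour $x''$.

Every path of three active vertices contains a marked edge.

If there is a marked edge, we make a *gain move*. In case (a) we append the block $(x,x')$. In case (b) we append $x$ and $x'$ as splits. In case (c) we append $x''$ as a split and $x$ as a merge. Each gain move adds one to $g$.

The rest of $H$ is connected. In cases (a) and (c) we removed a path of vertices of degree two. In case (b), if $x'$ disconnected $H-x$, one of its edges would be a bridge of $H$.

The 2-edge-connected components of the rest form a tree. We orient this tree towards the exit and treat it from the leaves. A one-vertex component is appended as a merge. Every other component is a new piece, a *child* of $H$.

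Each component receives at least one new input, since $H$ had no bridge. At most three edges leave the two removed vertices. So all but at most two components receive exactly one new input, and none receives more than three.

**Step 2: Neutral moves.** Suppose no edge is marked. If $H$ is a cycle, it is a triangle, and we append a rung followed by the exit. Otherwise we claim that $H$ contains a maximal path of active vertices whose removal leaves it 2-edge-connected.

Say that two edges of $H$ are *in series* if they form a cut. Deleting a series class leaves a ring of 2-edge-connected parts, some of which may be single vertices. Take the class of the two edges at an active vertex. If all parts not containing the exit are single vertices, they form the required path.

If not, choose among all classes a minimal part $P$ that has several vertices and does not contain the exit. By 3-edge-connectivity of the closed skeleton, $P$ contains an active vertex. The class of this vertex lies inside $P$, and $H-P$ lies in one of its parts. By minimality the other parts are single vertices. This proves the claim.

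Since nothing is marked, the path has one or two vertices. We append it as a split or as a rung, and continue in the same piece. Such a *neutral move* activates two new vertices, so it does not decrease the number of active vertices.

A piece with no gain move therefore ends as a triangle and never has more than two active vertices. If it is the first piece, the skeleton is a pure ladder. If it is a child, it starts with at least two active vertices, by 3-edge-connectivity. So it starts with exactly two, joined by a short or wild edge.

**Step 3: Counting.** Let $\mathcal M$ be the set of edges that are marked at the moment of some gain move. Consider one gain move. If its piece has had a neutral move, all marked edges lie within distance two of the vertices activated by the last one. Otherwise each marked edge is within distance two of a new input, or was already marked at the gain move of the parent. Hence $|\mathcal M|=O(g)$.

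At most $g$ children contain a gain move, and $O(g)$ children receive more than one new input. In any other child, one of the two active vertices was active in the parent, and the other was neither active nor the exit. The edge between them is then wild or belongs to $\mathcal M$, by (b). So there are $O(g+1)$ children.

A one-vertex component with exactly one new input was active in the parent. Such components form paths in the trees. Each path ends at a child or at a component with several new inputs, so there are $O(g+1)$ paths. Any three consecutive vertices of a path contain an edge of $\mathcal M$, and that edge lies in no later piece. So there are $O(g+1)$ one-vertex components.

It follows that there are $O(g+1)$ merges outside rungs. Since splits and merges are equally numerous, the same holds for splits.

Finally, consider a rung that starts a maximal ladder. Either one of its inputs comes from a vertex outside the rungs, or its inputs come from two different rungs. In the second case its middle edge is wild, or it was marked by (b) just after the earlier of these two rungs. The move that followed was then a gain move. Both cases occur $O(g+1)$ times. ∎

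## 6. Graph estimates

In this section we assume (3.3) for the lines. We decompose each line into four parts: the short and long reference parts, a *strip line* $D\mathbf 1_{\mathcal S}$, and a *tiny line* $D\mathbf 1_{\mathcal S^c}$. From $H^{-b}$ to $H^b$, the first three have norm $O(\Theta^C)$ and the last has norm $O(\Theta^C\mu)$.

A reference line has a symbol of size $O(\ell^N\langle\xi\rangle^{-1})$ in the time frequency $\xi$. For a short line this improves to $O(\ell^N(T/T_1+|\xi|)^{-1})$. Hence a short line has norm $O(\lambda^{1/2})$ from $H^{-b}$ to $L^2$, and from $L^2$ to $H^b$.

An ordering writes a skeleton as a composition of operators on tensor products of the spaces $\ell^2_k\otimes H^{\pm b}$. Its norm is at most the product of the norms of its lines, vertices, blocks and ladders. In a block we may choose which of the two vertices is the split.

### 6.1. Vertices, blocks and ladders

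**Lemma 11.** *A split maps $\ell^2\otimes L^2$ to $\ell^2\otimes\ell^2\otimes\mathcal H^{-b}$ with norm $O(\Theta^C)$. The norm is $O(\Theta^C\varrho^{1/4})$ if one prong is restricted to $\mathcal S$. At fixed momenta, a split maps $H^b$ to $\mathcal H^{-b}$ with norm $O((TV)^{1/2}\langle T\Omega\rangle^{-1/2+2\varepsilon})$. The adjoint statements hold for merges.*

*Proof.* We have $\int\langle\xi'\rangle^{-2b}\langle\xi-\xi'\rangle^{-2b}d\xi'\lesssim\langle\xi\rangle^{-1+4\varepsilon}$. So the squared norm of the image of $f(\tau)$ at fixed momenta is
$$\lesssim TV\int\langle\xi+T\Omega\rangle^{-1+4\varepsilon}|\widehat{\mathbf 1_If}(\xi)|^2d\xi .$$
Integration in $p$ and Lemma 8 give the first two claims. Peetre's inequality gives the third. ∎

Two consequences will be used. First, a two-vertex graph whose lines have norms $F(p)$ and $F'(q)$ has norm
$$\lesssim\mathsf K\big(F\,F'(k-\cdot)\big)(k).\tag{6.1}$$
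Second, consider a block with total momentum $k$ and a middle edge of norm one. By the inequality of arithmetic and geometric means, its kernel in momentum, valued in operators from $\mathcal H^b$ to $\mathcal H^{-b}$, has norm
$$\lesssim\mathsf K(p',p)+\mathsf K(k-p',k-p).\tag{6.2}$$

Ladders can be very long, so we cannot afford a factor $\Theta^C$ for each rung. The next two lemmas remove this loss.

**Lemma 12.** *Let $\frac14<\beta<\frac12$ and $N\ge0$. Take a block whose middle edge is a reference kernel, and multiply each of its four legs by $\ell^N$. Its norm from $\ell^2\otimes\ell^2\otimes\mathcal H^\beta$ to $\ell^2\otimes\ell^2\otimes\mathcal H^{-\beta}$ is $O(1)$. If the middle edge is long, the norm is $O(\mu^2)$.*

*Proof.* Let $f(q)$ be the symbol of the middle edge. Decompose this edge into pieces with $T|\tau_1-\tau_2|\approx r$, for $r=1,2,4,\dots$, where the first piece covers $T|\tau_1-\tau_2|\lesssim1$. It suffices to bound each piece by $r^{-c\alpha}$, with $c$ depending only on $d$.

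Let $p_i,\xi_i$ be the incoming momenta and time frequencies, and $k_i,\xi_i'$ the outgoing ones. Let $\Omega_1,\Omega_2$ be the phases of the two vertices. Up to bounded factors, the kernel of a piece is
$$|s_{p_1}s_{p_2}s_{k_1}s_{k_2}|^{1/2}f(q)\;r\hat\varphi\Big(r\frac{\xi_1'-\xi_1}T-r\Omega_1\Big)\,\delta\big(\xi_1'+\xi_2'-\xi_1-\xi_2-T\Omega_1-T\Omega_2\big).$$
The function $\hat\varphi$ is bounded, and it decays rapidly when $r>1$.

Apply the Cauchy–Schwarz inequality. Assign the weight $|s_{k_1}s_{k_2}|\langle\xi_1\rangle^{-2\beta}\langle\xi_2\rangle^{-2\beta}$ to the integral over the incoming variables, and the symmetric weight to the other integral. Bound the product of the two brackets by $\langle\xi_1\rangle^{-4\beta}+\langle\xi_2\rangle^{-4\beta}$. Each term is integrable in its own variable. In the $i$-th term, fix $\xi_i$ and integrate in $q$ using (4.1) at $k_i$. The result is
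$$O\big(\ell(k_i)\sup|f|w^{-1/8}\big),$$
even if the integrand contains powers of $\ell(p_1)$ and $\ell(p_2)$. Schur's test, with a high power of $\ell(k_1)\ell(k_2)$ as test function, now bounds the weighted piece by $C_N\sup|f|w^{-1/8}$.

To obtain decay, let $f_h$ be $f$ mollified at scale $h$. By the bound just proved, $f-f_h$ contributes $O(h^\alpha)$. In physical space, the piece with symbol $f_h$ acts by multiplication. Expanding $f_h$ in a Fourier series in $q^2,\dots,q^d$ and using Lemma 7, we see that the multiplier is $O(Th^{-d}r^{-7/6})$. It is supported in $|\tau_1-\tau_2|\lesssim r/T$. Since $\beta>\frac14$, elements of $\mathcal H^\beta$ have $L^2$ traces on the lines $\tau_1-\tau_2=\text{const}$. So for $N=0$ this part has norm $O(h^{-d}r^{-1/6})$.

Take $h=r^{-1/(12d)}$. Interpolating the resulting bound for $N=0$ with the bound $O(1)$ for $2N$ completes the proof. ∎

**Lemma 13.** *Let $\frac14<\beta<\frac12$ and $K\ge1$. Consider a chain of $j$ blocks joined by pairs of rails, in which all middle edges and internal rails are reference kernels. Assume that the response lines from each vertex lead out of the chain. For small $\lambda$, its norm from $\ell^2\otimes\ell^2\otimes\mathcal H^\beta$ to $\ell^2\otimes\ell^2\otimes\mathcal H^{-\beta}$ is at most $C_KK^{-j}$.*

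*Proof.* Suppose one pair of rails has no response line pointing left. Then every pair to its right has a response line pointing right, since otherwise the vertices in between would be trapped. So the chain has a position such that each pair to its left contains a response line pointing left, and each pair to its right contains one pointing right.

Choose one such line in each of these pairs, and write it as
$$e^{\gamma\tau}\big(e^{-\gamma(\tau-\tau')}R^0\big)e^{-\gamma\tau'} .$$
The middle factor has norm $O(\ell^N\gamma^{2\beta-1})$ from $H^{-\beta}$ to $H^\beta$. The other rails have norm $O(\ell^N)$. We move the weights $\ell^N$ to the adjacent blocks.

In all but four blocks, the outer exponentials cancel or combine into $e^{\pm\gamma(\tau_1-\tau_2)}$. On the short part of the middle edge, this factor is absorbed in the dyadic cutoffs, uniformly in $\gamma$ for small $\lambda$. On the long part it costs $C_\gamma\mu^2\le1$. By Lemma 12 the chain has norm at most $C_\gamma(C\gamma^{2\beta-1})^j$. Take $\gamma$ large. ∎

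### 6.2. The sum of all skeletons

Let $Z=\{k:k^1=0,\ k^j\in\pi\mathbb Z\text{ for }j\ge2\}$. Points within distance $\lambda$ of $Z$ lie in $\mathcal S$.

**Proposition 14.** *If $\operatorname{dist}(k,Z)\ge\lambda$, the skeletons contribute $O(\Theta^C\mu^2)$ to $|\Sigma_i(k)|_b$ and to $|\Pi_{ij}(k)|_b$. If $\operatorname{dist}(k,Z)<\lambda$, they contribute $O(\Theta^C\mu)$ to $|\Sigma_i(k)|_b$ and $O(\Theta^{C_0})$ to $|\Pi_{ij}(k)|_b$. The exponent $C_0$ does not depend on $C_1$.*

*Proof.* We set aside the pure ladders with no strip line and at most one tiny line. These are the graphs of ladder shape in which each middle edge is short or tiny, and we treat them in Steps 2 and 3.

**Step 1: All other skeletons.** Let $h$ be the number of tiny lines. Apply Lemma 10, counting strip lines as long. Count the tiny lines as long if $h\ge2$, and as wild if $h=1$. Let $u$ be the number of rungs with a strip line among their rails, and put $g'=g+h+u$.

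Call a rung *free* if its middle edge and its four rails are reference kernels. There are $O(g'+1)$ vertices outside free rungs and $O(g'+1)$ maximal ladders of free rungs. Each such vertex costs $\Theta^C$. Each such ladder with $j$ rungs costs $C_KK^{-j}$.

The following each give an additional factor at most $\mu^2$:

- a block with a long reference middle edge, by Lemma 12;
- a short stem, because the vertex needs only $L^2$ regularity on its stem;
- a block whose middle edge is a strip line, since that line is a prong of the split;
- a rung with a strip rail, once we choose its split so that this rail is a prong.

Each tiny line gives a factor $\mu$. By Lemma 10, either $h\ge2$ or $g+u\ge1$. So the skeleton has norm at most
$$\Theta^{C(g'+1)}\min(\mu^2,\mu^{g'/2})\prod K^{-j},$$
with the product taken over the maximal free ladders.

After contracting these ladders, there are at most $(Cg'+C)^{Cg'+C}$ labelled graphs with a given $g'$. This is at most $\Theta^{C(g'+1)}$, since $g'\lesssim m$. A ladder with $j$ rungs has total weight at most $C^j$ over all its labellings, including the powers of $\rho_0$. Taking $K$ large and summing, we obtain $O(\Theta^C\mu^2)$.

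**Step 2: Pure ladders with $\operatorname{dist}(k,Z)\ge\lambda$.** At one end both rails are reference kernels. Reversing the ordering if necessary, we assume this end is $v_{\rm in}$. Let $P$ be the projection onto time frequencies at most $\lambda^{-1/4}$. Insert $1=P+(1-P)$ on both prongs of $v_{\rm in}$, and on its stem after the multiplication by $\mathbf 1_I$.

If $1-P$ falls on the stem, we gain $\lambda^{b/4}$, since the input lies in $H^b$ and the vertex needs only $L^2$. If $1-P$ falls on a prong, the rail maps its range from $H^{-b}$ to $L^2$ with norm $O(\Theta\lambda^{1/8})$. We then make this rail the stem of the split in the first rung.

In the remaining term, $|\Omega|\le3\lambda^{7/4}$ at $v_{\rm in}$. As a trigonometric polynomial in $p$, the function $\Omega$ has nonconstant coefficients proportional to $1-e^{-ik^1}$ and $1-e^{-ik^1\pm2ik^j}$. One of them has size $\gtrsim\lambda$. By the standard sublevel estimate for polynomials of bounded degree, $p$ is confined to a set of measure $O(\lambda^{c})$, with $c=c(d)>0$. By (6.2) and Lemma 8, the first rung maps $L^{9/5}_p$ to $L^2_p$ with norm $O(\Theta^C)$. Hölder's inequality therefore gains $\lambda^{c/18}$.

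In all cases the gain is at most $\mu^2$. The other rungs are summed as in Step 1.

**Step 3: Pure ladders with $\operatorname{dist}(k,Z)<\lambda$.** Those with a tiny line sum to $O(\Theta^C\mu)$. The others contain only reference kernels and sum to $O(\Theta^{C_0})$, which suffices for $\Pi_{ij}$.

For $\Sigma_i$, let $v_{\rm in}$ be the end whose external leg is a field half-edge. Let $\tau$ be its time, and let $\tau_1,\tau_2$ be the times of the first rung. Recombine the short and long parts of the two rails at $v_{\rm in}$. One of these rails is a response line leaving $v_{\rm in}$.

If $\tau$ lies between $\tau_1$ and $\tau_2$, both rails have duration $O(T_1/T)$, because the rung is short. Making one of them a stem gains $\lambda^{1/2}$.

Otherwise $\tau<\min(\tau_1,\tau_2)$, and the other rail is a covariance line. The two choices of the response rail leave the rest of the graph unchanged. They add up to
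$$R^0(\tau_1,\tau;p)\,R^0(\tau_2,\tau;q)\,\big[\sigma_p\,\chi n^{z_i^2}(\tau,q)+\sigma_q\,\chi n^{z_i^2}(\tau,p)\big].$$
The function $\chi n^\rho$ is even and invariant under translations by $Z$, and $q=k-p$. Unless $|s_p|\lesssim\lambda$, we have $\sigma_q=-\sigma_p$. The bracket and its time derivatives are then $O(\lambda^\alpha\varrho^{-C})$. If $|s_p|\lesssim\lambda$, the factor $V^{1/2}$ at $v_{\rm in}$ gains $\lambda^{1/2}$. So these graphs sum to $O(\Theta^C\mu^2)$. ∎

## 7. The proof of the main theorem

### 7.1. Proof of Proposition 4

We prove (3.3) for the truncations at total degree $j$ in $(z_1,z_2)$, by induction on $j$. Every self-energy contains at least two factors of $z$. Its truncation at degree $j$ therefore involves only lines of lower degree, and Section 6 applies.

Let $\Xi=(\Xi^R,\Xi^C)$ be the difference between $(\Sigma_i,\Pi_{ij})$ and $(S(z_i^2),\,z_iz_j\mathsf M'[C^{z_iz_j}])$. It is the sum of three terms:

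- the part $\mathsf PD$ of the two-vertex graph that is linear in $D$;
- the part of that graph that is quadratic in $D$;
- the skeletons.

By (6.1) and Lemma 8, $|\mathsf PD|_b\lesssim\Theta^C\mathsf K\mathsf d\lesssim\Theta^C\mu$, and the quadratic part is $O(\Theta^C\mu^2)$. With Proposition 14, this gives $|\Xi^R|_b\lesssim\Theta^C\mu$ for every $k$.

By (3.2) and a Neumann series, $R_i=(1+\bar R\,\Xi^R)^{-1}\bar R$ satisfies the bounds of Lemma 9(b). We insert these bounds into
$$R_i-R^0=-R^0\big(S(1)+\Xi^R-\chi\nu\big)R_i$$
and into the formula for $C_{ij}$ in (3.2). The result is $\mathsf d\lesssim\Theta^{C'}$ for all $k$, with $C'$ independent of $C_1$. We choose $C_1=C'+1$. This proves the second half of (3.3).

Off $\mathcal S$, equation (2.5) says that $G^0$ solves the Dyson equations with response $(\partial_\tau+\nu)^{-1}$ and source $z_iz_jQ(n^{z_iz_j},n^{z_iz_j})\delta(\tau-\tau')$. Subtract these from (3.2) and use Lemma 9(a). We obtain $D=\mathsf G\Xi+O(\Theta^C\mu^2)$, where
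$$\mathsf G\Xi=\big(-R^0\Xi^R_iR^0,\ \ R^0\Xi^C_{ij}R^{0*}-R^0\Xi_i^RC^{z_iz_j}-C^{z_iz_j}\Xi_j^{R*}R^{0*}\big).$$
Hence, for all $k$, and in the norm that defines $\mathsf d$,
$$D=\mathsf G\mathsf PD+O\big(\Theta^C(\mu^2+\mathbf 1_{\mathcal S})\big).\tag{7.1}$$

The operator $\mathsf P$ is a sum of blocks with reference middle edges, acting on $D$ as a pair of total momentum zero. Each term of $\mathsf G$ is a pair of reference rails containing a response line that points outward. Lemma 13 with $\beta=\beta_0$ shows that $\sum_j(\mathsf G\mathsf P)^j$ has norm $O(\Theta^C)$ on $L^2_k(\mathcal H^{\beta_0})$. Since $\mathcal S$ has measure $O(\varrho)$, the norm of $D$ in this space is $O(\Theta^C\mu^2)$. The norm of $\mathcal H^{-\beta_0}$ dominates $|\cdot|_b$. So Lemma 12 and one more use of (7.1) give
$$\|\mathsf d\|_{L^2}\lesssim\Theta^C\mu^2 .$$

It remains to pass from $L^2$ to $L^\infty$. By (7.1) and (6.1),
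$$\mathsf d\lesssim\Theta^C(\mathsf K\mathsf d+\mu^2+\mathbf 1_{\mathcal S}).\tag{7.2}$$
Put $F=\mathsf K\mathsf d$. Lemma 8 gives $F\lesssim\Theta^C(\mathsf KF+\mu^2)$ and $\|F\|_{L^2}\lesssim\Theta^C\mu^2$. Each iteration of the pointwise inequality multiplies the integrability exponent by $5/4$. After a number of iterations depending only on $\kappa$, we have $\|F\|_{L^r}\lesssim\Theta^C\mu^2$ with $T^{1/r}\le\mu^{-1/2}$. A last iteration gives $\|F\|_{L^\infty}\lesssim\Theta^C\mu^{3/2}$.

By (7.2), $\mathsf d\le\mu$ off $\mathcal S$ for small $\lambda$. No constant depends on $j$, so the induction is complete. ∎

### 7.2. Proof of Theorem 3

Let $X=\rho_0^{m/100}$. Since $L\le\exp(\lambda^{-\varepsilon/2})$, the number $X$ dominates every fixed power of $L$ and $\lambda^{-1}$. We work in the real Hilbert space of functions on $\Lambda^*$ with $a(-k)=\overline{a(k)}$. The symbol $\nabla$ denotes the derivative with respect to $a(0)$.

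Reading off the coefficient of $z_1^nz_2^n$ in $C_{12}$, Proposition 4 gives
$$\mathbb E|a_n(\tau,k)|^2\lesssim\Theta^C\rho_0^{-2n},\qquad n\le m.\tag{7.3}$$
The covariance of $a(0)$ is bounded below, and $a_n$ has degree at most $n+1$. The Hermite expansion therefore gives $\mathbb E\|\nabla a_n\|_{HS}^2\lesssim(n+1)\,\mathbb E\|a_n\|^2$. Let $\mathcal E$ be the event that $\|a(0)\|\le X$ and
$$\int_I\big(\|a_n\|^2+\|\nabla a_n\|^2_{HS}\big)d\tau\le X^2\rho_0^{-2n}\quad\text{for all }n\le m .$$
By Markov's inequality, $\mathbb P(\mathcal E^c)\le X^{-1}$.

Put $A=\sum_{n\le m}a_n$ and $U=\nabla A$. Summing the equations for the $a_n$ gives $\partial_\tau A=\mathcal N(A,A)+r$, where
$$r=-\sum_{\substack{n,n'\le m\\ n+n'\ge m}}\mathcal N(a_n,a_{n'})-\sum_{\substack{n\le m\\ n+2j>m}}S_ja_n .$$
We have $\|\mathcal N(a,a')\|\le T^{1/2}\|a\|\|a'\|$ and $\|S_j\|_{L^2\to L^2}\lesssim\Theta\rho_0^{-2j}$. So on $\mathcal E$ both $r$ and $\nabla r$ have norm at most $X^{-96}$ in $L^1(I)$. The equations for $A$ and $U$ then give $\|A\|+\|U\|\le X^3$ on $I$.

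Equation (2.1) is Hamiltonian. Indeed $\mathcal N(a,a)=\mathcal J\,H_\tau'(a)$, where $H_\tau$ is a real cubic form and $\mathcal J=i\sigma_k$ is orthogonal and antisymmetric. Hence
$$\partial_\tau U=\mathcal JH_\tau''(A)U+\nabla r,\qquad U(0)=1 .$$
In the derivative of $U^{\top}\mathcal J^{-1}U$, the terms containing $H_\tau''$ cancel. Therefore $U^{\top}\mathcal J^{-1}U=\mathcal J^{-1}+O(X^{-93})$, and so $\|U^{-1}\|\le2X^3$.

Write the exact solution as $a=A+Ue$. Then
$$\partial_\tau e=U^{-1}\big(\mathcal N(Ue,Ue)-r-(\nabla r)e\big),\qquad e(0)=0 .$$
A continuity argument gives $\|e\|\le X^{-90}$ on $I$. Thus, on $\mathcal E$, the solution exists on $I$ and $\|a-A\|\le X^{-87}$.

Next we remove the indicator of $\mathcal E$. For $n\le\frac1{10}\log X$, hypercontractivity gives
$$\|\mathbf 1_{\mathcal E^c}a_n(\tau,k)\|_{L^2(\mathbb P)}\le X^{-1/4}3^{(n+1)/2}\|a_n(\tau,k)\|_{L^2(\mathbb P)} .$$
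For larger $n$ we use (7.3) alone. It follows that, for some $c'>0$,
$$\mathbb E\big[\mathbf 1_{\mathcal E}\,a(\tau,k)\overline{a(\tau',k)}\big]=\mathbb E\big[A(\tau,k)\overline{A(\tau',k)}\big]+O(e^{-c'm}).$$

The expectation on the right is the sum of all coefficients of $C_{12}$. By Proposition 4, it differs from $C^1(\tau,\tau';k)$ by $O(\mu)$ off $\mathcal S$ and by $O(\Theta^C)$ on $\mathcal S$. Off $\mathcal S$ we have
$$C^1(\tau,\tau';k)=e^{-\int_{\tau'}^\tau\nu}\,n(\tau',k).$$
This proves (ii) with $c=\varepsilon/2$. Since $\mathcal S$ has measure $O(\varrho)$, it also proves (i). ∎
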